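\documentclass[11pt]{amsart}

\usepackage{times,amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newenvironment{pf}{\par\noindent{\it Proof:}\quad}{\hfill$\Box$\vskip 12pt}

\newcommand{\BR}{\mathbf{R}}
\newcommand{\BH}{\mathbf{H}^3}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}

\title{Area Minimizing Laminations from Codimension One Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we solve the codimension one foliated Plateau problem in the class of area minimizing boundaries. Given any metric on a closed manifold, and a foliation or lamination with properly embedded lifted leaves, we replace these leaves by an invariant family of non-crossing area minimizing hypersurfaces at bounded distance. No transverse measure or curvature condition is needed. The proof constructs equivariant maps to trees on which the fundamental group acts only by homeomorphisms. In particular, every taut foliation of a closed $3$-manifold is shadowed by a minimal lamination in every metric.
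\end{abstract}

\maketitle

\section{Introduction}

A linear foliation of a torus survives any change of the metric, provided that one allows gaps to open between its leaves. In dimension two, this goes back to Morse and Hedlund \cite{Mor,He}. Moser and Bangert developed the higher dimensional theory for graphs \cite{Mos,Ba2}. Caffarelli and de la Llave proved that for a periodic metric on $\BR^n$, every hyperplane is within a uniform distance of an area minimizing hypersurface which does not cross its translates \cite{CL}. On other closed manifolds, real homology classes of codimension one are represented by measured minimal laminations \cite{AB,Bac}. The gaps cannot be avoided in general \cite{Ba1}, and recent work on them can be found in \cite{Ng}.

The same question can be asked for any foliation of a closed Riemannian manifold: can all the leaves be replaced by minimal ones, simultaneously and without creating crossings? This is the codimension one form of the foliated Plateau problem studied by Gromov \cite{Gr}. A smooth taut foliation is minimal for \emph{some} metric by Sullivan's theorem \cite{Su1}, but here the metric is given. In dimension three, Calegari asked which metrics make a taut foliation minimal, and when one metric works for several foliations \cite[Questions 4.1, 4.2]{Ca1}. In his remarks on these questions, he proposed passing to laminations. He also noted that the leaves of a proper foliation of a hyperbolic manifold can be minimized depth by depth, if they extend continuously to infinity.

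As far as we know, the existing results for a prescribed metric rely on one of two extra structures. The first is an invariant transverse measure, which provides a total area to minimize. This covers the results on tori above, and the case of a compact leaf \cite{FHS}. The second is negative curvature together with control of the leaves at infinity, which provides barriers \cite{An,Gr,BL}. A taut foliation need not come with either. We prove that neither is necessary.\\

\noindent{\bf Theorem \ref{main}} Let $M$ be a closed Riemannian $n$-manifold. There is $R>0$, depending only on $M$, with the following property. Let $\Lambda$ be a codimension one foliation or lamination of $M$ whose leaves lift to properly embedded hypersurfaces in the universal cover. Then each side $H$ of each lifted leaf can be replaced by an area minimizing set $H^*$, which agrees with $H$ outside the $R$-neighborhood of the leaf. The map $H\mapsto H^*$ is equivariant and preserves inclusions, and no two of the sets $H^*$ cross.

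If $\Lambda$ is a taut foliation, then the hypersurfaces $\partial H^*$ are nonempty, and are at uniformly bounded Hausdorff distance from the corresponding leaves. If $n\leq7$, then the closure of the union of the $\partial H^*$ projects to a minimal lamination of $M$.\\

The hypothesis on the lifted leaves holds for all taut foliations and essential laminations of closed $3$-manifolds \cite{Ca2,GO}. The leaf space may branch in both directions, and $\Lambda$ need not be co-orientable. For linear foliations of a torus, we recover the theorem of \cite{CL} for Riemannian area, with its uniform constant. As in that paper, we minimize among all competitors, so the topological type of the leaves is not controlled (see Section 3).

Here is the outline of the proof. The lifted leaves are dual to a tree $T$, and we look for an equivariant map from the universal cover to $T$ with area minimizing level sets. The action on $T$ is not isometric, so such maps have no energy. We cut the cover into small cells instead, and let each cell choose a point of $T$ at which the pulls of its neighbors balance. A fixed point theorem gives an equilibrium, and the balance conditions make all its level sets globally minimizing among unions of cells, up to a small error. The level sets could still escape to infinity as the cells shrink. We prevent this by tying each cell weakly to a base point. The resulting bound does not depend on the strength of the ties, so we can remove them in the limit.

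\section{The Construction}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $n\geq2$, $X$ is its universal cover, and $\Gamma$ is the deck group. Measurable subsets of $X$ are identified if they differ by a null set. We write $E^c=X\sm E$, $|E|$ for the volume, $P(E;U)$ for the perimeter in an open set $U$, and $P(E)=P(E;X)$. The boundary $\partial E$ consists of the points whose neighborhoods all meet both $E$ and $E^c$ in positive volume. $N_t(A)$ is the open $t$-neighborhood of $A$.

For sets of finite perimeter, we refer to \cite{AFP,Ma}. We will use compactness and lower semicontinuity in $L^1_{loc}$, and the inequality
\begin{equation}\label{submod}
P(E\cap F;U)+P(E\cup F;U)\leq P(E;U)+P(F;U).
\end{equation}

\begin{defn}
A set $E$ of locally finite perimeter is {\em area minimizing} if $P(E;U)\leq P(E';U)$ whenever $U$ is bounded and open, and $E'$ agrees with $E$ outside a compact subset of $U$. We allow $E=\emptyset$ and $E=X$. Two sets $E,F$ {\em cross} if $E\cap F$, $E\cap F^c$, $E^c\cap F$ and $E^c\cap F^c$ all have positive volume.
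\end{defn}

\begin{defn}
A {\em tree} is a compact metric space $(T,d)$ in which any two points $a,b$ are joined by a unique arc $[a,b]$, and this arc is isometric to an interval. A {\em branch at} $p$ is a component of $T\sm\{p\}$. The {\em hull} of a finite set is the union of the arcs between its points. Group actions on trees are by homeomorphisms. They preserve arcs, but need not preserve $d$.
\end{defn}

A connected subset of a tree contains the arc between any two of its points. A branch at $p$ is open, its frontier is $\{p\}$, and its complement is connected. Since $2d(a,[p,b])=d(a,p)+d(a,b)-d(p,b)$, the condition $a\notin[p,b]$ is open in $(a,p,b)$.

We will detect minimizers by the following one-sided condition on a measurable set $E$, where $0\leq\eta\leq1$:
\begin{equation}\label{star}
P(E\cap F)\leq P(F)+\eta\,|F\sm E|.
\end{equation}
We call $E$ an {\em $\eta$-barrier} if \eqref{star} holds for all bounded sets $F$ of finite perimeter. An $\eta$-barrier has locally finite perimeter, and $L^1_{loc}$ limits of $\eta$-barriers are $\eta$-barriers. The next lemma is standard.

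\begin{lem}\label{barrier}
{\rm(a)} If $E$ and $E^c$ are $0$-barriers, then $E$ is area minimizing.

{\rm(b)} There are $\rho,\delta>0$, depending only on $M$, such that every $\eta$-barrier $E$ with $|B_{2\rho}(x)\sm E|<\delta$ contains $B_\rho(x)$.
\end{lem}

\begin{pf}
(a) Let $E'$ be a competitor in $U$ with $P(E';U)<\infty$. Let $V\supset\overline U$ be a bounded open set of finite perimeter. Take $F=(E\cup E')\cap V$ in \eqref{star}. As $F$ and $E\cap F$ agree outside a compact subset of $U$, we get $P(E;U)\leq P(E\cup E';U)$. The same argument for $E^c$ gives $P(E;U)\leq P(E\cap E';U)$. Add the two inequalities and use \eqref{submod}.

(b) Let $2\rho$ be less than the injectivity radius of $M$, and put $v(t)=|B_t(x)\sm E|$. For almost every $t<2\rho$, \eqref{star} with $F=B_t(x)$ gives $P(E;B_t(x))\leq v'+v$. By the isoperimetric inequality in small balls,
$$c\,v^{1-1/n}\leq P(B_t(x)\sm E)\leq 2v'+v,$$
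where $c=c(M)>0$. If $\delta^{1/n}\leq c/2$, then $(v^{1/n})'\geq c/(4n)$ almost everywhere on $\{v>0\}$. So $v(\rho)>0$ would imply $v(2\rho)\geq(c\rho/4n)^n$, which is impossible for $\delta$ small.
\end{pf}

The construction has four parts. In the first three, we fix a tree $T$ with an action of $\Gamma$, and a base point $o\in T$. We build a sequence of piecewise constant equivariant maps $X\to T$, prove estimates which keep it from escaping, and take the limit. In the last part, we apply the result to the tree dual to a lamination.

\subsection{The Sequence}

\ \\

We begin with some choices which depend only on $M$. Let $D$ be a bounded fundamental domain of finite perimeter, obtained for instance by lifting the simplices of a smooth triangulation. Let $\Omega\supset N_{2\rho}(D)$ be a bounded connected open set with smooth (possibly empty) boundary. By the relative isoperimetric inequality, there is $C_1$ with
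\begin{equation}\label{iso}
\min\{|\Omega\cap E|,|\Omega\sm E|\}\leq C_1P(E;\Omega)\quad\text{for all }E.
\end{equation}
Cover $\Omega$ by small open balls $U_1,\dots,U_m$, each of which projects injectively to $M$. Then $D_i=U_i\cup(D\sm\Gamma U_i)$ is a bounded fundamental domain of finite perimeter which contains $U_i$. Put $D_0=D$, let $W$ be the closure of $D_0\cup\dots\cup D_m$, and define
$$S=\{\gamma\in\Gamma \mid \gamma W\cap W\neq\emptyset\},\qquad C_0=\sum_{i=1}^mP(D_i).$$
The set $S$ is finite and symmetric, and contains the identity. Fix an integer $L\geq1$ such that
$$\delta':=C_0C_1/L<\delta .$$

Next, we define the cells. Let $F_0$ be a set of finite perimeter with $N_{\rho/2}(D)\subset F_0\subset N_\rho(D)$. As $L^1(X)\times\BR$ is separable, we can choose a sequence $F_1,F_2,\dots$ which is dense among the bounded sets of finite perimeter for the distance $|F\triangle F'|+|P(F)-P(F')|$. Let $\QQ_k$ be the partition of $X$ generated by all translates of $D_0,\dots,D_m,F_0,\dots,F_k$. Its members of positive volume are the {\em cells}. The partition is locally finite, and each cell has finite perimeter and lies in one translate of $D$. So $\Gamma$ permutes the cells freely, with finitely many orbits.

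For distinct cells, let $w(Q,Q')=\Area(\partial^*Q\cap\partial^*Q')$. Here $\partial^*$ is the reduced boundary, and $\Area$ is the $(n-1)$-dimensional Hausdorff measure. Extend $w$ additively to pairs of disjoint unions of cells. By the structure theorem for partitions into sets of finite perimeter \cite[Theorem 4.17]{AFP}, every union of cells $E$ satisfies
\begin{equation}\label{cells}
P(E;U)=\sum_{Q\subset E,\ Q'\subset E^c}\Area(U\cap\partial^*Q\cap\partial^*Q').
\end{equation}
In particular, $P(E)=w(E,E^c)$.

Now fix $k$ and $\eta\in(0,1]$. To each cell $Q$, attach a new symbol $\widehat Q$, called its {\em anchor}, and put $w(Q,\widehat Q)=\eta|Q|$. The {\em neighbors} of $Q$ are its anchor and the finitely many cells $Q'$ with $w(Q,Q')>0$. Any equivariant map $u$ from the cells to $T$ is extended to the anchors by
$$u(\widehat Q)=\gamma o\quad\text{if }Q\subset\gamma D.$$
We also regard $u$ as a piecewise constant map $X\to T$.

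In the following lemma, $\sigma_p(Q,x)$ should be thought of as the force with which the neighbor $x$ pulls $u(Q)$ toward the point $p$.

\begin{lem}\label{equil}
There are an equivariant map $u=u_{k,\eta}$ from the cells to $T$, and numbers $\sigma_p(Q,x)$ with $|\sigma_p(Q,x)|\leq w(Q,x)$, for all $p\in T$, all cells $Q$ and all neighbors $x$ of $Q$, such that:
\begin{enumerate}
\item[(i)] $\sum_x\sigma_p(Q,x)\leq0$;
\item[(ii)] $\sigma_p(Q,Q')+\sigma_p(Q',Q)\geq0$ for neighboring cells $Q,Q'$;
\item[(iii)] $\sigma_p(Q,x)=w(Q,x)$ if $u(Q)\notin[p,u(x)]$;
\item[(iv)] $\sigma_p(Q,x)=\sigma_q(Q,x)$ if $u(Q)\notin[p,q]$;
\item[(v)] $\sigma_{\gamma p}(\gamma Q,\gamma x)=\sigma_p(Q,x)$ for all $\gamma\in\Gamma$.
\end{enumerate}
\end{lem}

\begin{pf}
Let $Q_1,\dots,Q_N$ be the cells in $D$, and identify equivariant maps $u$ with points of $T^N$. For $Q\subset\gamma D$ and a neighbor $x$, put $\ell(Q,x)=d(\gamma^{-1}u(Q),\gamma^{-1}u(x))$. Given $\epsilon>0$, define the {\em tensions}
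\begin{align*}
\tau(Q,Q')&=w(Q,Q')\min\{1,(\ell(Q,Q')+\ell(Q',Q))/\epsilon\},\\
\tau(Q,\widehat Q)&=w(Q,\widehat Q)\min\{1,\ell(Q,\widehat Q)/\epsilon\}.
\end{align*}
They are $\Gamma$-invariant, symmetric in $Q,Q'$, and continuous in $u$. Moreover, $\tau(Q,x)=0$ when $u(Q)=u(x)$.

For $u\in T^N$ and $1\leq i\leq N$, consider the function on $T$
$$f_{i,u}(y)=d(y,u(Q_i))^2+\sum_x\tau(Q_i,x)\,d(y,u(x)).$$
It is strictly convex along arcs, so it has a unique minimum point $\Phi_i(u)$. By compactness and uniqueness, $\Phi=(\Phi_1,\dots,\Phi_N)$ is a continuous self-map of $T^N$. A tree is a compact absolute retract \cite{Bo}. Hence $T^N$ is a retract of the Hilbert cube, and $\Phi$ has a fixed point $u^\epsilon$. From now on, $\tau$ denotes the tensions of $u^\epsilon$.

Let $B$ be a branch at $a=u^\epsilon(Q_i)$. The arcs from $a$ to the finitely many points $u^\epsilon(x)\in B$ have a common initial segment. Moving $y$ from $a$ a small distance $t$ along this segment cannot decrease $f_{i,u^\epsilon}$. Letting $t\to0$, we obtain
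\begin{equation}\label{balance}
\sum_{u^\epsilon(x)\in B}\tau(Q,x)\ \leq\sum_{u^\epsilon(x)\notin B}\tau(Q,x)
\end{equation}
for $Q=Q_i$. (This is trivial if the left sum is empty.) Since $\tau$ is invariant and $\Gamma$ takes branches to branches, \eqref{balance} holds for every cell $Q$ and every branch $B$ at $u^\epsilon(Q)$.

Define $\sigma^\epsilon_p(Q,x)=\tau(Q,x)$ if $u^\epsilon(Q)\notin[p,u^\epsilon(x)]$, and $\sigma^\epsilon_p(Q,x)=-\tau(Q,x)$ otherwise. If $u^\epsilon(Q)=p$, all signs are negative. If not, the sign is positive exactly when $u^\epsilon(x)$ lies in the branch at $u^\epsilon(Q)$ which contains $p$. So (i) for $\sigma^\epsilon$ follows from \eqref{balance}. If both signs in (ii) are negative, then each of $u^\epsilon(Q)$, $u^\epsilon(Q')$ lies on the arc from $p$ to the other. Then they are equal and the tension vanishes, which proves (ii). Property (iv) for $(u^\epsilon,\sigma^\epsilon)$ follows from the inclusion $[p,y]\subset[p,q]\cup[q,y]$ and the same inclusion with $p,q$ exchanged. Property (v) is clear.

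By Tychonoff's theorem, $u^\epsilon$ and all the numbers $\sigma_p^\epsilon(Q,x)$ converge along a subnet as $\epsilon\to0$. Call the limits $u$ and $\sigma_p(Q,x)$. Properties (i), (ii) and (v) pass to the limit, and so does (iv), since its hypothesis is open. Finally, suppose that $u(Q)\notin[p,u(x)]$. Then eventually the same holds for $u^\epsilon$. Also $u(Q)\neq u(x)$, so $\ell(Q,x)$ stays away from zero, and eventually $\tau(Q,x)=w(Q,x)$. This proves (iii).
\end{pf}

\subsection{The Estimates}

\ \\

All our estimates come from summing (i) over a finite set of cells. We first show that the local balance conditions imply a global minimizing property.

\begin{lem}\label{minim}
Let $C\subset T$ be connected. Then $E=u_{k,\eta}^{-1}(C)$ satisfies \eqref{star} for every finite union $F$ of cells of $\QQ_k$.
\end{lem}

\begin{pf}
Choose $p\in C$, and sum (i) over the cells $Q$ of $A=F\sm E$. The terms with both cells in $A$ have nonnegative sum by (ii). If $Q'\subset E$, then $[p,u(Q')]\subset C$ does not contain $u(Q)$, so $\sigma_p(Q,Q')=w(Q,Q')$ by (iii). We bound each remaining term below by $-w(Q,x)$. This gives
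$$w(A,E)\leq w(A,F^c)+\eta|A|.$$
Therefore
\begin{align*}
P(E\cap F)&=w(E\cap F,A)+w(E\cap F,F^c)\\
&\leq w(A,F^c)+\eta|A|+w(E\cap F,F^c)=P(F)+\eta|A|,
\end{align*}
which is \eqref{star}.
\end{pf}

\begin{lem}\label{compact}
Let $k_j\to\infty$, $\eta_j\to\eta$, and $E_j=u_{k_j,\eta_j}^{-1}(C_j)$, where $C_j\subset T$ is connected. The perimeter of $E_j$ in a bounded open set $U$ is bounded by a constant depending only on $U$ and $M$. A subsequence of $\{E_j\}$ converges in $L^1_{loc}$, and every such limit is an $\eta$-barrier.
\end{lem}

\begin{pf}
For the bound, apply Lemma \ref{minim} to a finite union $F\supset U$ of translates of $D$. Compactness follows. Each $F_i$ is a union of cells of $\QQ_{k_j}$ for large $j$. By lower semicontinuity, a limit $E$ satisfies \eqref{star} for every $F_i$. By density and lower semicontinuity again, it satisfies \eqref{star} for every $F$.
\end{pf}

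So far, nothing prevents these limits from being $\emptyset$ or $X$. To measure how far the values of $u$ have moved from $o$, let $T_r$ be the hull of the finite set $S^ro$, for $r\geq1$. It is closed and connected, and
$$T_r\subset T_{r+1},\qquad sT_r\subset T_{r+1},\qquad [o,so]\subset T_1\qquad(s\in S).$$
Let $\mathcal B_r$ be the set of components of $T\sm T_r$. The main point of the next lemma is that the constant in (b) does not depend on $k$, $\eta$ or $T$.

\begin{lem}\label{flux}
Let $u=u_{k,\eta}$.

{\rm(a)} If $A\subset D$ is a union of cells and $u(A)\cap T_1=\emptyset$, then $\eta|A|\leq P(D\sm A)$.

{\rm(b)} $\displaystyle\sum_{r\geq1}\ \sum_{B\in\mathcal B_r}P(u^{-1}(B);\Omega)\leq C_0$.
\end{lem}

\begin{pf}
Let $D'$ be one of $D_0,\dots,D_m$, and let $A\subset D'$ be a union of cells with $u(A)\cap T_1=\emptyset$. We sum (i), with $p=o$, over the cells $Q\subset A$.

The anchor of $Q$ is mapped to a point of $So$. So by (iii), the anchors contribute exactly $\eta|A|$. Every neighboring cell of $Q$ lies in $sD'$ for some $s\in S$. Consider the neighboring pairs $(Q,sQ')$ with $Q,Q'\subset A$ and $s\neq1$. They are permuted by the involution $(Q,sQ')\mapsto(Q',s^{-1}Q)$. Since $u(Q)\notin[o,so]$, properties (iv), (v) and (ii) give
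$$\sigma_o(Q,sQ')+\sigma_o(Q',s^{-1}Q)=\sigma_{so}(Q,sQ')+\sigma_{so}(sQ',Q)\geq0 .$$
Thus these pairs have nonnegative sum, and we can discard them. What remains is
\begin{equation}\label{periodic}
\eta|A|+\sum_{Q,Q'\subset A}\sigma_o(Q,Q')+\sum_{Q\subset A,\ Q'\subset\Gamma(D'\sm A)}\sigma_o(Q,Q')\leq0,
\end{equation}
where the sums are over ordered pairs of neighboring cells.

For (a), take $D'=D$. The first sum is nonnegative by (ii). Hence, by the invariance of $w$,
$$\eta|A|\leq w(A,\Gamma(D\sm A))=w(\Gamma A,D\sm A)\leq P(D\sm A).$$

For (b), take $D'=D_i$ with $i\geq1$, and $A=A_r=D_i\sm u^{-1}(T_r)$. Call an ordered pair $(Q,Q')$ of neighboring cells in $D_i$ {\em separated} if $u(Q)\in B$ and $u(Q')\notin B$ for some $B\in\mathcal B_r$. For such a pair, $[u(Q),u(Q')]$ contains a point $y\in T_r$. If $u(Q)$ were on $[o,u(Q')]$, it would be on $[o,y]\subset T_r$, which is false. So $\sigma_o(Q,Q')=w(Q,Q')$ for separated pairs.

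We now look at the other terms of \eqref{periodic}. A pair of cells in $A_r$ is separated if and only if the reversed pair is. So the non-separated pairs in the first sum contribute a nonnegative amount by (ii). In the second sum, all pairs with $Q'\subset D_i$ are separated. For the other pairs, $Q'\subset s(D_i\sm A_r)$ with $s\in S\sm\{1\}$, and hence $[o,u(Q')]\subset T_{r+1}$. By (iii), such a term can be negative only if $Q\subset A_r\sm A_{r+1}$. It follows that
$$\sum_{B\in\mathcal B_r}P(u^{-1}(B);U_i)\leq\sum_{(Q,Q')\text{ separated}}w(Q,Q')\leq w(A_r\sm A_{r+1},D_i^c).$$
The first inequality holds by \eqref{cells}, because the reduced boundary of a cell outside $D_i$ misses the open set $U_i\subset D_i$. The sets $A_r\sm A_{r+1}$ are disjoint subsets of $D_i$. So the sum of the right hand sides over $r$ is at most $P(D_i)$. Summing over $i$ proves (b).
\end{pf}

We can now show that the sequence does not escape.

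\begin{lem}\label{noescape}
Fix $\eta\in(0,1]$. For all sufficiently large $k$, we have $|\Omega\sm u_{k,\eta}^{-1}(T_L)|\leq\delta'$.
\end{lem}

\begin{pf}
Write $u_k=u_{k,\eta}$. By Lemma \ref{flux}(b), for each $k$ there is $r\leq L$ with
$$\sum_{B\in\mathcal B_r}P(u_k^{-1}(B);\Omega)\leq C_0/L.$$
If each $u_k^{-1}(B)$ fills at most half of $\Omega$, then summing \eqref{iso} over $B$ gives $|\Omega\sm u_k^{-1}(T_r)|\leq\delta'$, and the conclusion holds for this $k$. Otherwise, by \eqref{iso}, there is $B\in\mathcal B_r$ such that $E_k=u_k^{-1}(B)$ satisfies $|\Omega\sm E_k|\leq\delta'$.

Suppose that the second case occurs for infinitely many $k$. By Lemma \ref{compact}, along a subsequence $E_k$ converges to an $\eta$-barrier $E$ with $|\Omega\sm E|<\delta$. By Lemma \ref{barrier}(b), $E\supset N_\rho(D)\supset F_0$. Thus $|F_0\sm E_k|\to0$.

Let $V=N_{\rho/4}(D)$, so that $\overline V$ lies in the interior of $F_0$. By Lemma \ref{minim},
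$$P(E_k;V)+P(E_k\cap F_0;X\sm\overline V)\leq P(E_k\cap F_0)\leq P(F_0)+\eta|F_0\sm E_k|.$$
The lower limit of the second term on the left is at least $P(F_0;X\sm\overline V)=P(F_0)$. Hence $P(E_k;V)\to0$. Next, \eqref{submod} gives
$$P(D\sm E_k)+P(D\cup E_k^c;V)\leq P(D)+P(E_k;V).$$
Since $D\cup E_k^c\to D$ in $L^1(V)$, the lower limit of the second term on the left is at least $P(D)$. Hence $P(D\sm E_k)\to0$.

However, $u_k(E_k)$ misses $T_1$. So Lemma \ref{flux}(a) gives $P(D\sm E_k)\geq\eta|D\cap E_k|\to\eta|D|>0$, a contradiction.
\end{pf}

\subsection{The Limit}

\ \\

We now refine the cells and remove the anchors at the same time. Recall that $D$, $S$ and $L$ depend only on $M$.

\begin{thm}\label{tree}
Let $\Gamma$ act by homeomorphisms on a tree $T$, and let $o\in T$. Then there is a measurable equivariant map $u:X\to T$, defined almost everywhere, such that $u^{-1}(B)$ is area minimizing for every branch $B$, and $u(D)$ lies in the hull of $S^Lo$.
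\end{thm}

\begin{pf}
Let $\eta_j=1/j$. By Lemma \ref{noescape}, we can choose $k_j\geq j$ so that $u_j=u_{k_j,\eta_j}$ satisfies $|\Omega\sm u_j^{-1}(T_L)|\leq\delta'$.

For $a,b\in T$, let $\pi_{ab}:T\to[a,b]\cong[0,d(a,b)]$ be the nearest point projection. Its superlevel sets are connected. By Lemma \ref{compact} and the coarea formula, the functions $\pi_{ab}\circ u_j$ are bounded in $BV_{loc}$. Let $a,b$ range over a countable dense subset of $T$. After passing to a subsequence, all these functions converge almost everywhere. These projections separate points, so they embed the compact space $T$ in a product of intervals. Therefore $u_j$ converges almost everywhere to an equivariant map $u:X\to T$.

By Lemma \ref{compact}, a further subsequence of the sets $u_j^{-1}(T_L)$ converges, in $L^1_{loc}$ and almost everywhere, to a $0$-barrier $E$ with $|\Omega\sm E|<\delta$. By Lemma \ref{barrier}(b), $E\supset D$. Since $T_L$ is closed, $u(x)\in T_L$ for almost every $x\in D$.

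Let $B$ be a branch at $p$. Suppose first that $|u^{-1}(p)|=0$. Then $u_j^{-1}(B)\to u^{-1}(B)$ in $L^1_{loc}$. Both $B$ and $T\sm B$ are connected, so $u^{-1}(B)$ and its complement are $0$-barriers by Lemma \ref{compact}.

In general, fix $b\in B$. Only countably many points of $T$ have a preimage of positive volume. So there are interior points $p_i$ of $[p,b]$ which tend monotonically to $p$, with $|u^{-1}(p_i)|=0$. The branches at $p_i$ which contain $b$ increase to $B$. Hence $u^{-1}(B)$ and its complement are limits of $0$-barriers, and are again $0$-barriers. Lemma \ref{barrier}(a) completes the proof.
\end{pf}

\subsection{Straightening the Leaves}

\ \\

The only feature of a lamination that we need at first is that its leaves do not cross.

\begin{defn}
A {\em nested family} is a collection $\HH$ of measurable subsets of $X$, different from $\emptyset$ and $X$, which is closed under complements and under the action of $\Gamma$, and no two of whose members cross.
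\end{defn}

\begin{thm}\label{nested}
There is $R>0$, depending only on $M$, such that every nested family $\HH$ admits a map $H\mapsto H^*$ to the area minimizing sets with the following properties:
\begin{enumerate}
\item $(\gamma H)^*=\gamma H^*$ for all $\gamma\in\Gamma$;
\item $H^*\triangle H\subset N_R(\partial H)$;
\item $H^*\subset X\sm(H^c)^*$, and $X\sm(H^c)^*\subset K^*$ whenever $H\subsetneq K$;
\item $(H^c)^*=X\sm H^*$, unless $\gamma H=H^c$ for some $\gamma\in\Gamma$.
\end{enumerate}
In particular, the map preserves inclusions, and no two of the sets $H^*$ cross.
\end{thm}

\begin{pf}
Let $R$ be larger than the diameter of $S^LD$. Assume first that $\HH$ is countable and nonempty. We use a version of the usual dual tree (compare \cite{Du}). Let $T$ be the set of functions $h:\HH\to[0,1]$ such that
$$h(H)+h(H^c)=1,\qquad h(H)\,h(K^c)=0\ \text{ whenever } H\subsetneq K.$$
This is a closed subset of $[0,1]^\HH$, and $\Gamma$ acts on it by the homeomorphisms $(\gamma h)(H)=h(\gamma^{-1}H)$. List the complementary pairs as $\{H_i,H_i^c\}$, and put $d(h,h')=\sum_i2^{-i}|h(H_i)-h'(H_i)|$. Since no two members cross, a value $h(H)\in(0,1)$ determines all other coordinates of $h$.

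We check that $T$ is a tree. For finitely many pairs, the same definition gives a finite metric tree with one edge for each pair, parametrized by the corresponding coordinate. This follows by induction. Indeed, if $H$ is a minimal member, then the pair $\{H,H^c\}$ attaches one edge to the tree of the other pairs, at the vertex where $h(K)=1$ exactly when $H\subset K$. Forgetting a pair is a surjection which collapses its edge. The space $T$ is the inverse limit of these finite trees, and its projection onto the $i$-th one changes distances by at most $2^{-i}$. So $T$ is a compact Gromov--Hausdorff limit of trees, and hence is a tree.

By the form of $d$, every coordinate is monotone along every arc. So $\{h(H)>\frac12\}$ and $\{h(H)<\frac12\}$ are connected, and they are the two branches at the unique point with $h(H)=\frac12$.

Choose representatives of the members of $\HH$. There is an invariant set $X_0$ of full measure on which all the countably many relations of inclusion, complement and translation between them hold pointwise. We can also assume that each indicator $1_H$ is constant on the part of $X_0$ in any component of $X\sm\partial H$. Pick $x_0\in D\cap X_0$, and define $o\in T$ by $o(H)=1_H(x_0)$. Then $(\gamma o)(H)=1_H(\gamma x_0)$.

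Let $u$ be given by Theorem \ref{tree}, and write $u_H(x)=u(x)(H)$. The sets $\{u_H>\frac12\}$ and $\{u_H\geq\frac12\}$ are area minimizing. If $H$ and $H^c$ are in the same orbit, let $H^*=\{u_H>\frac12\}$. The other orbits come in complementary pairs. In each pair, use $H^*=\{u_H>\frac12\}$ for one orbit, and $H^*=\{u_H\geq\frac12\}$ for the other.

Properties (1), (4) and the first part of (3) are immediate. If $H\subsetneq K$, then
$$X\sm(H^c)^*\subset\{u_H\geq\tfrac12\}\subset\{u_K=1\}\subset K^*,$$
which is the rest of (3). By equivariance, it is enough to prove (2) in $D$. Let $x\in D\cap X_0$ with $\dist(x,\partial H)\geq R$. The ball $B_R(x)$ misses $\partial H$ and contains $S^Lx_0$. So the $H$-coordinate equals $1_H(x)$ on $S^Lo$, and therefore on its hull. Thus $u_H(x)=1_H(x)$ for almost every such $x$, which proves (2).

Now let $\HH$ be arbitrary. The space $\MM$ of area minimizing sets is compact in $L^1_{loc}$. Each instance of (1)--(4) is a closed condition on finitely many coordinates of $\MM^\HH$. Finitely many instances involve only members of a countable nested subfamily, so they can be satisfied together. By Tychonoff's theorem, all of them can be satisfied together.

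Finally, by (3), $H\subset K$ implies $H^*\subset K^*$. If $H\subset K^c$, then $H^*\subset(K^c)^*$ is disjoint from $K^*$. If $H^c\subsetneq K$, then $H^*\cup K^*=X$. Up to exchanging $H$ and $K$, these are all the cases, so $H^*$ and $K^*$ never cross.
\end{pf}

We assume that foliations and laminations have $C^1$ leaves with continuously varying tangent planes. No transverse smoothness is required. A foliation is {\em taut} if every leaf meets a closed transversal. Since $X$ is simply connected, a connected properly embedded hypersurface $\lambda$ divides $X$ into two components, its {\em sides}, and each has boundary $\lambda$.

A side contained in $N_R(\lambda)$ may be replaced by the empty set in Theorem \ref{nested}. The next lemma excludes this for taut foliations.

\begin{lem}\label{deep}
Let $\Lambda$ be a taut foliation of $M$ with properly embedded lifted leaves. For every $t>0$, there is $t'>0$ with the following property. For every lifted leaf $\lambda$ and every $y\in\lambda$, each side of $\lambda$ contains a point $z\in B_{t'}(y)$ with $\dist(z,\lambda)>t$.
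\end{lem}

\begin{pf}
Co-orient the lifted foliation, and let $\Gamma_0$ be the subgroup of index at most two which preserves the co-orientation. Let $H_\lambda$ be the positive side of $\lambda$. Write $\lambda<\mu$ if a positive transversal runs from $\lambda$ to $\mu$. A positive transversal cannot leave a positive side. So $\lambda<\mu$ implies that $\mu\subset H_\lambda$ and that $\lambda$ is on the negative side of $\mu$. Hence $\overline{H_\mu}\subset H_\lambda$.

Define $\theta(\lambda)=\sup\{\dist(x,\lambda)\mid x\in H_\lambda\}\in(0,\infty]$. This function is $\Gamma_0$-invariant, and $\lambda<\mu$ implies $\theta(\mu)\leq\theta(\lambda)$. Along a lift of a closed transversal, it is monotone and periodic, and so it is constant. By tautness, $\theta$ is locally constant on $X$, and therefore constant.

Suppose that $\theta<\infty$. Take $x_j\in H_{\lambda_j}$, with nearest points $y_j\in\lambda_j$, such that $\dist(x_j,y_j)\to\theta$. After translating by $\Gamma_0$ and passing to a subsequence, $x_j\to x$ and $y_j\to y$. Choose leaves $\mu'<\mu$ through plaques below $y$ in a flow box. For large $j$, we have $\mu<\lambda_j$, and so $H_\mu$ contains the open ball of radius $\dist(x_j,y_j)$ about $x_j$. Hence the closed ball of radius $\theta$ about $x$ lies in $\overline{H_\mu}\subset H_{\mu'}$. This gives $\theta(\mu')>\theta$, a contradiction. So $\theta=\infty$.

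Given $y\in X$, take a leaf $\mu$ through a plaque just above $y$, and a point $z\in H_\mu$ with $\dist(z,\mu)>t$. Every leaf $\lambda$ passing close enough to $y$ satisfies $\lambda<\mu$, so $z\in H_\lambda$ and $\dist(z,\lambda)>t$. Since $X/\Gamma_0$ is compact, this gives a uniform $t'$. The negative sides are treated in the same way.
\end{pf}

\begin{thm}\label{main}
Let $M$ be a closed Riemannian $n$-manifold. There is $R>0$, depending only on $M$, with the following property. Let $\Lambda$ be a codimension one foliation or lamination of $M$ with properly embedded lifted leaves. Then there is a map $H\mapsto H^*$, from the sides of the lifted leaves to pairwise non-crossing area minimizing sets, which satisfies {\rm(1)--(4)} of Theorem \ref{nested}. Moreover:

{\rm(a)} If $\Lambda$ is a taut foliation, then every $\partial H^*$ is nonempty, and its Hausdorff distance from the leaf $\partial H$ is bounded in terms of $M$ and $\Lambda$.

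{\rm(b)} If $n\leq7$, then the closure of $\bigcup_H\partial H^*$ is the lift of a minimal lamination of $M$, nonempty in case {\rm(a)}. Its leaves lift to components of boundaries of area minimizing sets.
\end{thm}

\begin{pf}
Let $\lambda\neq\mu$ be lifted leaves. Since $\mu$ lies in one side of $\lambda$, the other side of $\lambda$ lies in a side of $\mu$. So the sides form a nested family, and Theorem \ref{nested} applies.

(a) By (2), $\partial H^*$ lies in the closure of $N_R(\partial H)$. Conversely, let $y\in\partial H$, and apply Lemma \ref{deep} with $t=R$. By (2), the connected set $B_{t'}(y)$ meets both $H^*$ and its complement in positive volume. Hence it meets $\partial H^*$.

(b) We use the regularity and compactness theory of area minimizing boundaries for $n\leq7$ \cite{Si,Ma}. They are smooth, properly embedded minimal hypersurfaces, and $L^1_{loc}$ convergence of the sets implies smooth convergence of the boundaries on compact sets. Since $M$ is compact, their second fundamental forms are uniformly bounded.

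Let $\mathcal E$ be the closure of the family $\{H^*\}$ in $\MM$. It is compact and invariant, and no two of its members cross. The union of the boundaries of its members is the closure of $\bigcup_H\partial H^*$. At a common point of two such boundaries, one lies locally on one side of the other. By the strong maximum principle, their components through this point coincide. So we have a family of disjoint minimal hypersurfaces with bounded second fundamental forms and closed union. Such a family is the set of leaves of a Lipschitz lamination \cite[Theorem A]{Bac}. This lamination is $\Gamma$-invariant, so it descends to $M$.
\end{pf}

Theorem \ref{nested} also applies to families which are given only at infinity. We say that two Jordan curves in a sphere {\em do not cross} if they bound disjoint open disks.

\begin{cor}\label{curves}
Let $\BH/\Gamma$ be a closed hyperbolic manifold, and give $\BH$ the lift of any Riemannian metric on it. Then every $\Gamma$-invariant family of pairwise non-crossing Jordan curves in the sphere at infinity is spanned by a $\Gamma$-invariant family of area minimizing boundaries, any two components of which are disjoint or equal.
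\end{cor}

\begin{pf}
Let $A,A'$ be the open disks bounded by a curve of the family. Let $f_A$ be the harmonic extension of $1_A-1_{A'}$ for the hyperbolic metric, and let $H_A=\{f_A>0\}$. As $f_A$ is analytic and nonconstant, its zero set is null, so $H_{A'}=H_A^c$. If two such disks $A,B$ are disjoint, then $A\subset B'$ and $B\subset A'$. So $f_A\leq-f_B$, and $H_A\cap H_B=\emptyset$. Thus the sets $H_A$ form a nested family.

The function $f_A$ tends to $1$ at the points of $A$, and to $-1$ at the points of $A'$. By (2), $H_A^*$ contains a neighborhood of each point of $A$, and misses a neighborhood of each point of $A'$. Hence the asymptotic boundary of $\partial H_A^*$ is the given curve. The components are disjoint or equal by the maximum principle, as above.
\end{pf}

\section{Final Remarks}

The usual way to obtain non-crossing minimizers, used for example in \cite{CL}, is to take the smallest minimizer in each class. This choice respects inclusions, which is enough when the leaves are linearly ordered. When the leaf space branches in both directions, two positive sides may be disjoint, and two others may cover $X$. Smallest minimizers are suited to the first situation and largest minimizers to the second, so neither choice handles both. The same difficulty lies behind the question whether least area planes with non-crossing asymptotic boundaries are disjoint, which is discussed in \cite{Co}. In Theorem \ref{nested} and Corollary \ref{curves}, we avoid it by producing all the hypersurfaces at once, as level sets of one map.

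Several ingredients of the proof have familiar models. Equivariant maps to trees are classical for isometric actions, where they are found by minimizing an energy \cite{GS}. In Lemma \ref{equil}, we replace minimization by an equilibrium in the manner of Nash \cite{Na}: each cell minimizes its own convex function. The numbers $\sigma_p$ then play the role of a discrete calibration, like Gabai's combinatorial volume preserving flows \cite{Ga2}. Approximating area minimizers by cuts in a cell decomposition appears in \cite{Su2}, and the anchors act like the $L^1$ fidelity term of \cite{CE}.

The simple connectivity of $X$ was used only for the sides and the co-orientation of the lifted leaves. So Theorems \ref{tree} and \ref{nested} hold, with the same proofs, on every connected regular cover of $M$. They also hold in every dimension, although for $n\geq8$ the hypersurfaces may have the usual singular set of dimension at most $n-8$.

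Finally, we point out what Theorem \ref{main} does not give. Different leaves may be replaced by the same hypersurface. A hypersurface $\partial H^*$ may be disconnected, and we do not claim that it is homeomorphic to the leaf $\partial H$. In dimension three, the theorem shows that every metric works for all taut foliations simultaneously, if leaves are compared by their order and up to bounded distance. It does not show that the minimal lamination is monotone equivalent to the foliation, which is the stronger form suggested in \cite{Ca1}. For that, one would need to minimize among planes, as in \cite{FHS} for a compact leaf. The normal form theorems of Brittenham and Gabai \cite{Br,Ga1} are combinatorial results in this direction. We do not know whether the hypersurfaces $\partial H^*$ can always be replaced by an invariant non-crossing family of least area planes.

\end{document}
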